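\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\DB}{\Delta_{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Global control of NLS in small time]{Global controllability in small time of the cubic Schr\"odinger equation around an obstacle}
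\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{93B05, 93C20, 35Q55}
\keywords{Nonlinear Schr\"odinger equation, global exact controllability, boundary control, exterior domains, random waves}

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger equation, focusing or defocusing, in a ball of $\R^2$ or $\R^3$ from which a non-trapping obstacle has been removed. We prove that a Dirichlet or Neumann control on the outer sphere can join two states of \emph{arbitrary size} in an \emph{arbitrarily short time}. The states are taken in $H^s$, $\frac12<s\le2$, with $s\ne\frac32$ in the Neumann case. In this geometry the result was known for small data and Dirichlet conditions. The theorem extends, without loss of derivatives, to the Dirichlet problem around two strictly convex obstacles. The proof sends two families of random high-frequency waves into the domain. Through the cubic term, the first produces a potential, and the second combines with this potential to produce a prescribed force.
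\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $n\in\{2,3\}$ and $\lambda\in\R\setminus\{0\}$. Let $\Theta\subset B_{R_0}\subset\R^n$ be a nonempty compact obstacle with smooth boundary and connected complement $\Omega$. Put
$$
\Omega_0:=\Omega\cap B_{R_0},\qquad\Gamma_1:=\partial B_{R_0},\qquad\Gamma_2:=\partial\Theta .
$$
We study the control system
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u+\lambda|u|^2u=0&\text{in }(0,T)\times\Omega_0,\\
\cB u=h&\text{on }(0,T)\times\Gamma_1,\\
\cB u=0&\text{on }(0,T)\times\Gamma_2,
\end{cases}
\end{equation}
where $\cB u=u$ (Dirichlet) or $\cB u=\partial_\nu u$ (Neumann). Capistrano--Filho, Rosier and Zhang raised the following problem \cite[Question $\mathcal B'$]{CRZ}.

\medskip
\noindent\textbf{Question.} \textit{Is every pair of states in $H^s(\Omega_0)$ joined by a solution $u\in C([0,T];H^s(\Omega_0))$ of \eqref{nls}, whatever the time $T>0$?}
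\medskip

The states must of course satisfy the condition on $\Gamma_2$ when it makes sense. We call $s$ \emph{admissible} if $\frac12<s\le2$ and, in the Neumann case, $s\ne\frac32$. For such $s$ we set
$$
X^s:=\{u\in H^s(\Omega_0):\ \cB u=0\text{ on }\Gamma_2\},
$$
the boundary condition being omitted in the Neumann case when $s<\frac32$.

For a non-trapping obstacle and Dirichlet conditions, \cite[Theorem 1.2]{CRZ} gives a positive answer for \emph{small} states in $X^1$ and $X^2$, and the same paper extends it to small states with $\frac n2<s\le2$. Here we answer the question for all states, all admissible $s$ and both boundary conditions.

\subsection{Previous works}
The known results for the cubic equation with a boundary control, or a localized additive control, are of two kinds.

In the first kind the time is arbitrary and the result is local. Rosier and Zhang \cite{RZ} control a bounded domain from its whole boundary, near a given smooth solution. The paper \cite{CRZ} treats \eqref{nls} near zero. It also treats internal controls near other trajectories, under a unique continuation hypothesis.

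In the second kind the data are large, and the control time depends on their size. These results combine stabilization with local control. They are due to Dehman, G\'erard and Lebeau \cite{DGL} on surfaces, and to Laurent \cite{La1,La2} on an interval and on some three-dimensional manifolds. Loyola \cite{Lo} removed the unique continuation hypothesis of \cite{DGL,La2}. In dimensions two and three, they concern the defocusing equation.

Whether one can have large data and short time together is discussed in the surveys \cite{Zu,La3}. Zhang and Li \cite{ZL} recently achieved this for globally Lipschitz nonlinearities under a convexity condition on the geometry, and for logarithmic nonlinearities in dimension one. Their results do not cover the cubic term. Small-time global exact controllability has also been obtained with bilinear controls \cite{BDR,Ne}, which act on the state through potentials inside the domain. We know of no earlier small-time global result for \eqref{nls}, even with a control on the whole boundary.

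\subsection{Main results}
Recall that $\Theta$ is \emph{non-trapping} if every generalized ray of geometric optics leaves each compact set in finite time.

\begin{theorem}[Global controllability in small time]\label{main}
Assume that $\Theta$ is non-trapping. Let $\cB$ be the Dirichlet or the Neumann condition, let $s$ be admissible, and let $T>0$. For all $u_0,u_1\in X^s$ there is a control $h$ such that \eqref{nls} has a solution
\begin{equation}\label{class}
u\in C([0,T];X^s)\cap C((0,T);X^2)\cap L^2(0,T;L^\infty(\Omega_0))
\end{equation}
with $u(0)=u_0$ and $u(T)=u_1$. It is the only solution in this class with data $u_0$ and $h$.
\end{theorem}

The control is the trace $h=\cB u|_{\Gamma_1}$. In the Dirichlet case it belongs to $C([0,T];H^{s-1/2}(\Gamma_1))$, as in \cite{CRZ}. In the Neumann case it belongs to $C((0,T);H^{1/2}(\Gamma_1))$, and also to $C([0,T];H^{s-3/2}(\Gamma_1))$ if $s>\frac32$. For $n=3$, the bound $s>\frac12$ is the scaling threshold of the equation.

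The proof allows some trapping. Let $\DB$ be the Laplacian on $\Omega$ with boundary condition $\cB$. A \emph{cut-off} is a real function $\chi\in C_c^\infty(\R^n)$ equal to $1$ near $\Theta$. A billiard trajectory in $\overline\Omega$ is a \emph{regular ray} if it comes from infinity and returns to infinity after finitely many reflections, all transversal. We shall only use the following hypothesis.
\begin{equation}\tag{H}
\boxed{\parbox{0.84\textwidth}{
(H1) For each cut-off $\chi$ there are $k_0,c,M>0$ such that $\chi(-\DB-k^2)^{-1}\chi$ extends holomorphically from $\operatorname{Im}k>0$ to $\{\operatorname{Re}k>k_0,\ |\operatorname{Im}k|<c\}$, with norm $O(|k|^M)$ on $L^2(\Omega)$.

(H2) Almost every $(x,\omega)\in\Omega\times\Sp$ lies on a regular ray.

(H3) $\Theta$ is a finite disjoint union of non-trapping obstacles.}}
\end{equation}

\begin{theorem}[Trapping obstacles]\label{trap}
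The conclusion of Theorem \ref{main} holds under \textup{(H)}. In particular it holds for the Dirichlet problem when $\Theta$ is the union of two disjoint convex bodies with positively curved boundaries.
\end{theorem}

\begin{remark}\label{remH}
For a non-trapping obstacle and either boundary condition, (H1) is Vainberg's theorem combined with the propagation theorem of Melrose and Sj\"ostrand \cite{Va,MS}; see also \cite{TZ}. For two convex bodies it is Ikawa's theorem \cite[Theorem 2.1]{Ik}; see \cite[Section 4]{Bu}, and \cite{Vac} for $n=2$.

For any smooth obstacle, almost every trajectory has only transversal reflections, which do not accumulate \cite[Chapter 6]{CFS}. So (H2) holds in the non-trapping case. It also holds for two convex bodies, where a trajectory that fails to escape lies on the stable or unstable manifold of the unique periodic ray. Thus Theorem \ref{main} is a special case of Theorem \ref{trap}.
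\end{remark}

\begin{corollary}[Control on the whole boundary]\label{whole}
Let $D\subset\R^n$ be a smooth bounded domain, $\frac12<s\le2$ and $T>0$. Any two states in $H^s(D)$ are joined in time $T$ by a solution $u\in C([0,T];H^s(D))\cap C((0,T);H^2(D))$ of the cubic equation in $D$. The control is its Dirichlet or Neumann trace on $\partial D$.
\end{corollary}

\subsection{Novelty and main ingredients}
By time reversal it is enough to reach zero. Near zero we follow the scheme of \cite{CRZ}. The new part is the passage from a large state to a small one. This would be immediate if we could apply a force everywhere in $\Omega_0$, and we use the nonlinearity to create such a force.

\begin{itemize}
\item[(i)] \emph{Weak errors are harmless.} High frequencies leave $\Omega_0$ quickly, so the localized Duhamel operator is compact. Hence an approximate solution that is bounded in a high $L^p$ space, and whose error tends to zero only weakly, can be corrected to an exact one (Proposition \ref{correct}).
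\item[(ii)] \emph{Waves create potentials.} A high-frequency linear wave $w$ acts on the state as the potential $2\lambda|w|^2$. We obtain in this way the range of the adjoint of the broken ray transform (Proposition \ref{potential}). We use random superpositions of wave packets, because a coherent wave forms caustics after reflection and loses the bounds needed in (i).
\item[(iii)] \emph{Potentials create forces.} We add a second random wave $w$ and choose a potential $V$ from (ii) that is correlated with it. The product $Vw$ then converges weakly to a prescribed force (Proposition \ref{force}). No injectivity of the broken ray transform is needed.
\end{itemize}

Exploiting the nonlinearity along a well-chosen trajectory is the idea of Coron's return method \cite{Co}. Generating new forces from fast oscillations goes back to Agrachev and Sarychev \cite{AS}; see \cite{Sa} for the cubic equation with controls that are not localized in space. Interacting waves serve as artificial sources in inverse problems \cite{KLU}. The good $L^p$ bounds of random waves are classical; see \cite{BL}.

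\subsection{Organization of the paper}
Section \ref{sec2} contains the linear estimates and the geometry of rays. Section \ref{sec3} treats small states and the regularization of rough ones. Section \ref{sec4} treats large states and proves the main results. Section \ref{sec5} lists what remains open.

\section{Linear estimates in exterior domains}\label{sec2}
From now on (H) holds and, unless stated otherwise, $0<T\le1$. We write
$$
P:=i\partial_t+\Delta,\qquad N(u):=\lambda|u|^2u,\qquad W(t):=e^{it\DB},\qquad\Omega^R:=\Omega\cap B_R,
$$
and $\cH^a$, $a\in\R$, for the Sobolev scale defined by $(1-\DB)^{a/2}$. Multiplication by a cut-off is bounded on every $\cH^a$. For $0\le a<\frac12$ we have $\cH^a=H^a(\Omega)$. For admissible $s$, the space $\cH^s$ is described in the same way as $X^s$. Reflection across $\Gamma_1$ gives an extension operator $E$, bounded from $X^s$ to $\cH^s$ for all admissible $s$, whose values are supported in a fixed ball. We denote by $H^{\sigma,q}$ the Bessel potential space on $\Omega$.

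\subsection{Smoothing and Strichartz estimates}

\begin{lemma}\label{smooth}
Let $\chi$ be a cut-off and $\eps>0$. There is $\Pi\in C_c^\infty(\R)$ such that $\Pi_\mu:=\Pi(\mu^{1+\eps}\sqrt{-\DB})$ satisfies, for every $J$,
\begin{equation}\label{high}
\|\chi W(t)(1-\Pi_\mu)\chi\|_{\cH^{-J}\to\cH^J}\le C_J,\qquad0<\mu\le|t|\le1 .
\end{equation}
Consequently, for $a\le a'$ and $0<|t|\le1$,
\begin{equation}\label{gain}
\|\chi W(t)\chi\|_{\cH^a\to\cH^{a'}}\le C|t|^{-(1+\eps)(a'-a)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_1$ be a cut-off equal to $1$ near $\supp\chi$, and let $R(k)$ be the continuation given by (H1) for $\chi_1$. Take $\Pi=1$ on $[0,k_0+1]$ and set $\beta(k):=\Pi(k/2)-\Pi(k)$. Then $1-\Pi_\mu$ is the sum of the operators $\beta_K:=\beta(\sqrt{-\DB}/K)$ over $K=2^j\mu^{-1-\eps}$, $j\ge0$. By Stone's formula,
$$
\chi_1(-\DB)^lW(t)\beta_K\chi_1=\frac1{\pi i}\int_0^\infty e^{-itk^2}\beta(k/K)\,k^{2l+1}\big(R(k)-R(k)^*\big)\,dk .
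$$
Cauchy's inequalities show that each derivative of $R$ is $O(k^M)$ on the support of the integrand. After $m$ integrations by parts, the norm on $L^2$ is therefore at most $CK^{M+2l+2}(K|t|)^{-m}$. This is $O(K^{-\infty})$, since $K|t|\ge K^{\eps/(1+\eps)}$.

Elliptic regularity gives $\|\chi u\|_{\cH^{2J}}\le C\sum_{l\le J}\|\chi_1\DB^lu\|_{L^2}$. Using this on the left, and by duality on the right, we find that $\chi W(t)\beta_K\chi$ is $O(K^{-\infty})$ from $\cH^{-2J}$ to $\cH^{2J}$. Summing over $K$ proves \eqref{high}. For \eqref{gain}, take $\mu=|t|$ and use the spectral theorem for the term containing $\Pi_\mu$.
\end{proof}

Given a cut-off $\chi$, and $F$ supported in a fixed ball, we set
$$
\cD F(t):=\chi\int_0^tW(t-\tau)F(\tau)\,d\tau .
$$

\begin{lemma}\label{duh}
Let $Z$ be a Banach space in which some $\cH^J$ embeds continuously. Assume that
$$
\|\chi W(\cdot)f\|_{L^p(0,1;Z)}\le C\|f\|_{\cH^\kappa}.
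$$
If $1<b\le p\le\infty$ and $0\le\kappa-a<1-\frac1b$, then $\cD$ is compact from $L^b(0,T;\cH^a)$ to $L^p(0,T;Z)$. For $p=\infty$ its range lies in $C([0,T];Z)$.
\end{lemma}

\begin{proof}
For $\mu=2^{-j}$, $j\ge1$, let $\cD_\mu$ be the part of $\cD$ where $\mu\le t-\tau<2\mu$. For $f$ supported in the fixed ball, write $f=\Pi_\mu f+(1-\Pi_\mu)f$. The hypothesis and \eqref{high}, applied with a larger cut-off, give
$$
\|\chi W(\cdot)f\|_{L^p(\mu,2\mu;Z)}\le C\mu^{-(1+\eps)(\kappa-a)}\|f\|_{\cH^a}.
$$
If $F$ is supported in a time interval of length $\mu$, Minkowski's and H\"older's inequalities yield
$$
\|\cD_\mu F\|_{L^pZ}\le C\mu^{\delta}\|F\|_{L^b\cH^a},\qquad\delta:=1-\tfrac1b-(1+\eps)(\kappa-a),
$$
and $\delta>0$ for small $\eps$. For general $F$, cut $(0,T)$ into intervals of length $\mu$. The images of the pieces have boundedly overlapping supports in time, and $b\le p$, so the same bound holds. Hence $\sum_\mu\cD_\mu$ converges in operator norm.

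It remains to see that each $\cD_\mu$ is compact. By \eqref{gain}, its kernel and the time derivative of its kernel are bounded from $\cH^a$ to $\cH^{J+1}$. Thus $\cD_\mu$ maps bounded sets to bounded equicontinuous subsets of $C([0,T];\cH^{J+1})$, supported in $\supp\chi$. The theorems of Rellich and Ascoli conclude the proof.
\end{proof}

\begin{proposition}[{Blair, Smith and Sogge \cite[Theorem 1.1]{BSS}}]\label{bss}
Let $\Theta$ be non-trapping and let $\cB$ be either boundary condition. Let $p>2$ and $q<\infty$ satisfy $\frac3p+\frac2q\le1$ if $n=2$, and $\frac1p+\frac1q\le\frac12$ if $n=3$. Then
$$
\|W(\cdot)f\|_{L^p(0,1;L^q(\Omega))}\le C\|f\|_{\cH^{\kappa_0}},\qquad\kappa_0:=\frac n2-\frac2p-\frac nq .
$$
\end{proposition}

\begin{lemma}\label{stri}
Under \textup{(H)}, for every cut-off $\chi$,
\begin{equation}\label{st1}
\|\chi W(\cdot)f\|_{L^6(0,1;H^{3/8,4})}\le C\|f\|_{\cH^{4/5}}.
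\end{equation}
Moreover, for each $s>\frac12$ there is $p>2$ such that
\begin{equation}\label{st2}
\|\chi W(\cdot)f\|_{L^p(0,1;L^\infty)}\le C\|f\|_{\cH^s}.
\end{equation}
\end{lemma}

\begin{proof}
We claim that, for $(p,q)$ as in Proposition \ref{bss},
\begin{equation}\label{st3}
\|\chi W(\cdot)f\|_{L^p(0,1;H^{\sigma,q})}\le C\|f\|_{\cH^\kappa},\qquad0\le\sigma\le2,\quad\kappa>\kappa_0+\sigma .
\end{equation}
The case $\sigma=0$, applied to $f$ and $\DB f$, gives the case $\sigma=2$ by elliptic regularity in $L^q$. Interpolation gives the others. So let $\sigma=0$. For a non-trapping obstacle there is nothing to prove.

In general, let $0\le\delta<\frac12$. By \eqref{gain}, the norm of $\chi W(t)\chi$ from $\cH^{-\delta}$ to $\cH^\delta$ is integrable in $t$. Young's inequality and the $TT^*$ argument give, for $a=0$,
\begin{equation}\label{kato}
\|\chi W(\cdot)f\|_{L^2(0,1;\cH^{a+\delta})}\le C\|f\|_{\cH^a}.
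\end{equation}
Applying this to $(1-\DB)f$ gives \eqref{kato} for $a=2$, and interpolation gives it for $0\le a\le2$.

Let $\Theta_j$ be the obstacles in (H3). Write $\chi=\sum\chi_j$, where $\chi_j$ equals $1$ near $\Theta_j$ and vanishes near the other obstacles. Put $u:=W(\cdot)f$. In $\R^n\setminus\Theta_j$ we have $P(\chi_ju)=[\Delta,\chi_j]u$. This source is supported away from the boundary, and by \eqref{kato} it belongs to $L^2H^{\kappa+\delta-1}$. We may assume that $\kappa-\kappa_0$ is small. Choose $\delta$ so close to $\frac12$ that $\kappa_0-(\kappa+\delta-1)<\frac12$. Proposition \ref{bss} and Lemma \ref{duh} with $b=2$, both applied to $\Theta_j$, bound $\chi_ju$ in $L^pL^q$. This proves \eqref{st3}.

For $(p,q)=(6,4)$ we have $\kappa_0\le\frac5{12}$, and $\frac5{12}+\frac38<\frac45$. This gives \eqref{st1}. For \eqref{st2}, take $q$ large, $p$ minimal, and $\sigma$ slightly larger than $n/q$. As $q\to\infty$, $\kappa_0+\sigma$ tends to $\frac13$ if $n=2$ and to $\frac12$ if $n=3$.
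\end{proof}

\subsection{Rays and wave packets}
Let $\mathcal L=\{\ell=(z,\omega):\omega\in\Sp,\ z\perp\omega\}$ be the manifold of oriented lines, with measure $d\ell=dz\,d\omega$. We identify a regular ray with its incoming line, so that regular rays form an open set $\cR\subset\mathcal L$. The ray $\ell$ is parametrized by arclength as $\gamma_\ell(\alpha)$, with $\gamma_\ell(\alpha)=z+\alpha\omega$ before the first reflection. By (H2), almost every $(x,\omega)$ lies on a regular ray $\ell(x,\omega)$. Define
$$
I\psi(\ell):=\int_\R\psi(\gamma_\ell(\alpha))\,d\alpha,\qquad I^*f(x):=\int_{\Sp}f(\ell(x,\omega))\,d\omega .
$$
Since the billiard flow preserves $dx\,d\omega$, we have
\begin{equation}\label{santalo}
\int_\cR f\,I\psi\,d\ell=\int_\Omega\psi\,I^*f\,dx,\qquad I^*1=|\Sp|\quad\text{a.e. in }\Omega .
\end{equation}

\begin{lemma}\label{rays}
If $f\in C_c^\infty(\cR)$, then $I^*f\in C^\infty(\overline\Omega)$. Moreover, there is an open set $O$ of full measure in $\Omega$ which is a union of balls $B$ with the following property. There is $0\le b\in C_c^\infty(\cR)$, with $I^*b>0$ on $B$, such that $\cN\psi:=I^*(b\,I\psi)$ satisfies, for all $\psi\in C_c^\infty(B)$,
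\begin{gather}
\cN\psi(x)=\int_{\Sp}b(\ell(x,\omega))\int_\R\psi(x+\alpha\omega)\,d\alpha\,d\omega,\qquad x\in B,\label{Nloc}\\
\|\cN\psi\|_{H^{\sigma+1}(\Omega^R)}\le C_R\|\psi\|_{H^\sigma(\R^n)},\qquad\sigma=\pm1,\quad R\ge R_0.\label{Nest}
\end{gather}
\end{lemma}

\begin{proof}
Let $I_0$ and $I_0^*$ be the same transforms for straight lines in $\R^n$. Fix a regular ray and a small neighbourhood $U$ of it in $\cR$. Let $\kappa_j:U\to\mathcal L$ assign to a ray the line carrying its $j$-th segment. By transversality and reversibility, $\kappa_j$ is a diffeomorphism onto its image.

Let $\zeta_j$ be a smooth function of the coordinate along the $j$-th segment of the fixed ray, equal to $1$ near that segment and vanishing slightly beyond its ends. The short prolongations of nearby segments lie in $\Theta$. Hence, if $U$ is small,
\begin{equation}\label{unfold}
I^*f=\sum_j\zeta_j\,I_0^*(f\circ\kappa_j^{-1})\quad\text{in }\Omega,\qquad f\in C_c^\infty(U).
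\end{equation}
A partition of unity gives the first assertion.

Suppose that two segments of a regular ray overlap. They cannot have the same direction, as the ray is not periodic. So the ray retraces itself, and it hits $\partial\Omega$ normally. The normal lines to $\partial\Omega$ have dimension $n-1<\dim\mathcal L$, so these rays form a null set. Every other regular ray has finitely many multiple points. By (H2) and Fubini's theorem, almost every $x_0\in\Omega$ is thus visited exactly once by some regular ray.

For such $x_0$, choose a ball $B'\Subset\Omega$ centred at $x_0$ and a neighbourhood $U$ of this ray, so small that the rays of $U$ meet $B'$ only along one segment, say the $j_0$-th. Take $0\le b\in C_c^\infty(U)$ positive at the chosen ray, and a smaller concentric ball $B$ on which $I^*b>0$. Then \eqref{Nloc} holds, and $I\psi=(I_0\psi)\circ\kappa_{j_0}$ on $U$. By \eqref{unfold} and duality, \eqref{Nest} follows from the classical property
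$$
I_0:H^\sigma_{\rm comp}(\R^n)\to H^{\sigma+1/2}_{\rm loc}(\mathcal L),\qquad\sigma\in\R .
$$
We recall its proof. In local coordinates $(y,\eta)\in\R^{n-1}\times\{|\eta|<1\}$, and up to a smooth factor, $I_0\psi=\int\psi(y+\alpha\eta,\alpha)\,d\alpha$. Its Fourier transform in $y$ is $\widehat\psi(\xi,-\eta\cdot\xi)$, and
$$
\int_{|\eta|<1}|\widehat\psi(\xi,-\eta\cdot\xi)|^2\,d\eta\le\frac C{|\xi|}\int_{|\tau|<|\xi|}|\widehat\psi(\xi,\tau)|^2\,d\tau .
$$
The range $|\xi|\le1$ is controlled because $\psi$ has compact support. So $I_0\psi\in L^2_\eta H_y^{\sigma+1/2}$, which proves the claim for $\sigma\le-\frac12$. A derivative in $\eta$ replaces $\psi$ by $\alpha\nabla_y\psi$, which proves it for $\sigma+\frac12\in\mathbb N$. The other cases follow by interpolation.
\end{proof}

Fix $g\in C_c^\infty(\R^n)$ with $\|g\|_{L^2}=1$. For $\rho=(y,\eta)\in\R^{2n}$ and small $\hbar>0$, put
$$
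g_\rho(x):=\hbar^{-n/4}g\big(\hbar^{-1/2}(x-y)\big)e^{ix\cdot\eta/\hbar}.
$$
Plancherel's theorem gives, for any window $g$,
\begin{equation}\label{bessel}
\Big\|\int c(\rho)g_\rho\,d\rho\Big\|_{L^2}\le(2\pi\hbar)^{n/2}\|g\|_{L^2}\|c\|_{L^2(\R^{2n})}.
\end{equation}
Let $x(\sigma,\rho)$ be the position at time $\sigma$ of the billiard trajectory starting from $y$ with velocity $2\eta$.

\begin{proposition}[Propagation along regular rays]\label{packet}
Let $\rho$ range over a compact subset of $\Omega\times(\R^n\setminus\{0\})$ whose trajectories are regular rays, and let $L,\delta>0$. Uniformly in $\rho$ and $|\sigma|\le L$,
$$
\|W(\hbar\sigma)g_\rho\|_{L^2(\{x\in\Omega:\,|x-x(\sigma,\rho)|>\delta\})}=O(\hbar^\infty).
$$
\end{proposition}

This is classical geometric optics with transversal reflections; see \cite{Ra}, \cite{ZZ} and \cite[Appendix A]{DZ}. The construction is the same for both boundary conditions. Near a reflection point, one adds to each plane wave $e^{i(x\cdot\xi-\sigma|\xi|^2)/\hbar}$ a wave $b(x,\xi;\hbar)e^{i(\phi(x,\xi)-\sigma|\xi|^2)/\hbar}$. Here $|\nabla\phi|=|\xi|$, and $\phi=x\cdot\xi$, $\partial_\nu\phi=-\xi\cdot\nu$ on $\partial\Omega$. The eikonal and transport equations are non-characteristic, and $\cB$ determines the boundary values of $b$ to all orders. Superposing in $\xi$ gives a solution modulo $O(\hbar^\infty)$, which non-stationary phase localizes on the reflected ray.

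\section{Controllability around the zero solution}\label{sec3}
A \emph{trajectory} is a solution of $Pu+N(u)=0$ in $\Omega_0$ that is continuous in time with values in some $X^s$. Nothing is required on $\Gamma_1$, since the control is read off as a trace. Trajectories can therefore be concatenated, and at each junction we may choose a new extension of the state to $\Omega$.

In this section $\chi$ is a cut-off with $0\le\chi\le1$ and $\chi=1$ on $B_{R_0}$, and $\varphi:=1-\chi^2$.

\subsection{Linear result}
The next lemma is a variant of the linear theorem of \cite{CRZ}, proved here under (H) and for both boundary conditions. Its last step is the regularity argument for the control operator of \cite{DL,EZ}.

\begin{lemma}\label{hum}
The operator $\Lambda:=\int_0^TW(-t)\varphi W(t)\,dt$ is invertible on $L^2(\Omega)$, and $\Lambda^{-1}$ is bounded on $\cH^2$.
\end{lemma}

\begin{proof}
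Let $S:L^2\to L^2(0,T;L^2)$ be given by $Sf=\chi W(\cdot)f$. Then $SS^*=\cD\chi+(\cD\chi)^*$ is compact, by Lemma \ref{duh} with $a=\kappa=0$ and $b=p=2$. Hence $\Lambda=T-S^*S$ is Fredholm of index zero.

Suppose that $\Lambda f=0$. Then $W(t)f=0$ outside $\supp\chi$ for $0\le t\le T$. The function $t\mapsto W(t)f$ is holomorphic in $\operatorname{Im}t<0$ and continuous up to the real axis. So $e^{\DB}f=W(-i)f$ also vanishes outside $\supp\chi$. This function is real analytic in the connected set $\Omega$. It therefore vanishes identically, and $f=0$. Thus $\Lambda$ is invertible.

A translation in the integral gives $\|W(-\tau)\Lambda W(\tau)-\Lambda\|\le2|\tau|$. Hence $\|W(-\tau)\Lambda^{-1}W(\tau)-\Lambda^{-1}\|\le C|\tau|$, and
$$
\|(W(\tau)-1)\Lambda^{-1}f\|_{L^2}\le C|\tau|\,\|f\|_{\cH^2}.
$$
Letting $\tau\to0$ gives $\|\Lambda^{-1}f\|_{\cH^2}\le C\|f\|_{\cH^2}$.
\end{proof}

\subsection{Nonlinear results}

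\begin{lemma}[Regularization]\label{reg}
Let $s$ be admissible and $u_0\in X^s$. For $T$ small enough, there is a trajectory
$$
u\in C([0,T];X^s)\cap C((0,T];X^2)\cap L^2(0,T;L^\infty)
$$
with $u(0)=u_0$. If $u_0\in X^2$, then $u\in C([0,T];X^2)$. If $T\le1$ is given and $\|u_0\|_{H^s}$ is small enough, the same holds on $[0,T]$, and $\|u(T)\|_{H^2}\le C_T\|u_0\|_{H^s}$.
\end{lemma}

\begin{proof}
We solve
\begin{equation}\label{yeq}
y=\chi W(\cdot)Eu_0+i\cD N(y)
\end{equation}
and take $u:=y|_{\Omega_0}$. For admissible $\sigma$, the usual product estimate in $H^\sigma\cap L^\infty$ and the fact that products preserve the boundary condition give
\begin{equation}\label{tame}
\|y_1\overline{y_2}y_3\|_{\cH^\sigma}\le C\sum_j\|y_j\|_{\cH^\sigma}\prod_{l\ne j}\|y_l\|_{L^\infty}.
\end{equation}
Let $p>2$ be given by \eqref{st2}, and let $Y:=C([0,T];\cH^s)\cap L^p(0,T;L^\infty)$. By \eqref{st2} and Minkowski's inequality, $\cD$ maps $L^1\cH^s$ to $Y$. By \eqref{tame}, the cubic term is a trilinear map from $Y^3$ to $L^1\cH^s$ with norm at most $CT^{1-2/p}$. So \eqref{yeq} is solved by contraction if $T$ or $u_0$ is small, and $\|y\|_Y\le C\|u_0\|_{H^s}$. If $u_0\in X^2$, then \eqref{tame} with $\sigma=2$ and Gronwall's lemma show that the local $\cH^2$ solution persists on $[0,T]$.

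Suppose now that $y\in C([t_1,T];\cH^\sigma)$ for some admissible $\sigma$, and let $t_1<t_2<T$. On $[t_2,T]$, the free term and the contribution of $\tau<t_1$ to $\cD N(y)$ are continuous in $\cH^2$, by \eqref{gain}. By \eqref{tame}, $N(y)\in L^{p/2}(t_1,T;\cH^\sigma)$. Lemma \ref{duh} then gives $y\in C([t_2,T];\cH^{\sigma'})$ for every $\sigma'\le2$ with $\sigma'<\sigma+1-\frac2p$. Finitely many such steps, through admissible indices, lead from $\cH^s$ to $\cH^2$ on any interval $[t,T]$ with $t>0$. When $\|y\|_Y\le1$, all these bounds are linear in $\|y\|_Y+\|u_0\|_{H^s}$.
\end{proof}

\begin{proposition}\label{local}
For each $T\in(0,1]$ there is $\delta>0$ with the following property. If $u_0\in X^2$ and $\|u_0\|_{H^{4/5}}\le\delta$, there is a trajectory $u\in C([0,T];X^2)$ from $u_0$ to $0$.
\end{proposition}

\begin{proof}
Using Lemma \ref{reg} with $s=\frac45$ on half of the interval, we may assume that $\|u_0\|_{H^2}$ is small. For $v\in C([0,T];\cH^2)$ put
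\begin{gather*}
f_v:=\Lambda^{-1}\Big(iEu_0-\int_0^TW(-\tau)N(v)\,d\tau\Big),\\
\mathcal Tv(t):=W(t)Eu_0+i\int_0^tW(t-\tau)\big(N(v)+\varphi W(\tau)f_v\big)\,d\tau .
\end{gather*}
Then $\mathcal Tv(0)=Eu_0$ and $\mathcal Tv(T)=0$. By Lemma \ref{hum} and \eqref{tame}, $\mathcal T$ is a contraction of a small ball of $C([0,T];\cH^2)$. Since $\varphi=0$ on $\Omega_0$, the fixed point restricts to a trajectory.
\end{proof}

\section{Controllability for large data}\label{sec4}

\subsection{Approximate controllability}

\begin{theorem}\label{approx}
Let $u_0\in X^2$, $0<T\le1$ and $\eps>0$. There is a trajectory $u\in C([0,T];X^2)$ with $u(0)=u_0$ and $\|u(T)\|_{H^{4/5}(\Omega_0)}\le\eps$.
\end{theorem}

For $R\ge R_0$ let $Q_R:=(0,T)\times\Omega^R$, and set
\begin{gather*}
\mathscr A_R:=C([0,T];H^2(\Omega^R))\cap C^1([0,T];L^2(\Omega^R)),\\
\mathscr W_R:=\{v\in\mathscr A_R:\ \cB v=0\text{ on }\partial\Theta,\ Pv\in\mathscr A_R\}.
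\end{gather*}
Since $n\le3$, $\mathscr A_R$ is an algebra of bounded functions. The proof of Theorem \ref{approx} has five steps.

\medskip
\noindent\textbf{Step 1.} \textit{Correction of weak approximate solutions.}

\begin{proposition}\label{correct}
Let $R>R'\ge R_0$, $v_k\in\mathscr W_R$ and $V_k,G_k\in\mathscr A_R$. Assume that $(v_k)$ and $(V_k)$ are bounded in $L^{30}(Q_R)$, and that
$$
\mathcal E_k:=Pv_k+V_kv_k+N(v_k)+G_k\rightharpoonup0\quad\text{weakly in }L^6(0,T;L^2(\Omega^R)).
$$
Then, for large $k$, there is $u_k\in\mathscr W_{R'}$ such that
$$
Pu_k+V_ku_k+N(u_k)+G_k=0\ \text{ in }Q_{R'},\qquad u_k(0)=v_k(0),
$$
and $u_k-v_k\to0$ in $C([0,T];H^{4/5}(\Omega^{R'}))$.
\end{proposition}

\begin{proof}
Let $\chi$ be a cut-off supported in $B_R$ and equal to $1$ on $B_{R'}$. Put
$$
\cF_k(r):=\chi\mathcal E_k+V_kr+N(v_k+r)-N(v_k).
$$
We solve $P\tilde r+\cF_k(\chi\tilde r)=0$ in $\Omega$, with $\cB\tilde r=0$ and $\tilde r(0)=0$. Then $r:=\chi\tilde r$ satisfies $r=i\cD\cF_k(r)$, and we shall take $u_k:=v_k+r$ on $Q_{R'}$.

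\smallskip
\textit{(a) Local existence.} We use Kato's argument \cite{Ka}. If $P\tilde r+F=0$, $\tilde r(0)\in\cH^2$ and $F\in W^{1,1}_tL^2$, then $\tilde r\in C_t\cH^2\cap C^1_tL^2$, and
\begin{equation}\label{dt}
\|\partial_t\tilde r(t)\|_{L^2}+\|\Delta\tilde r(t)\|_{L^2}\le C\Big(\|\Delta\tilde r(0)\|_{L^2}+\|F(0)\|_{L^2}+\int_0^t\|\partial_tF\|_{L^2}\,d\tau\Big).
\end{equation}
Now $\cF_k$ is a cubic polynomial in $r,\bar r$ with coefficients in $\mathscr A_R$, and its leading coefficient is constant. So
\begin{equation}\label{dtF}
\|\partial_t\cF_k(r)\|_{L^2}\le C_k(1+\|r\|_{L^\infty}^2)(1+\|\partial_t\tilde r\|_{L^2}).
\end{equation}
A contraction for the $C_tL^2$ distance, in a ball of $L^\infty_t\cH^2\cap W_t^{1,\infty}L^2$, gives a solution on a maximal interval with right endpoint $T_k\le T$. By \eqref{dt}, \eqref{dtF} and Gronwall's lemma, it exists on all of $[0,T]$ provided that $r\in L^2(0,T_k;L^\infty)$.

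\smallskip
\textit{(b) A bound uniform in $k$.} Let $Y_t:=C([0,t];\cH^{4/5})\cap L^6(0,t;H^{3/8,4})$. We apply Lemma \ref{duh} with $\kappa=\frac45$, using \eqref{st1} for the second norm. Since $\frac45<1-\frac16$ and $\frac45-\frac38<1-\frac12$, the operators
$$
\cD:L^6(0,t;L^2)\to Y_t,\qquad\cD:L^2(0,t;H^{3/8})\to Y_t
$$
are compact, with norms bounded uniformly in $t\le T$. In particular $\eps_k:=\|\cD(\chi\mathcal E_k)\|_{Y_T}\to0$.

Put $y(t):=\|r\|_{Y_t}$. We have $\cH^{4/5}\subset L^4\cap L^{30/7}$ and $H^{3/8,4}\subset L^8$. H\"older's inequality and the fractional Leibniz rule give, on $(0,t)$,
\begin{align*}
\big\|(|V_k|+|v_k|^2)r\big\|_{L^6L^2}&\le C\|r\|_{L^{12}L^4}\le C\|y\|_{L^{12}(0,t)},\\
\|v_kr^2\|_{L^6L^2}&\le\|v_k\|_{L^6L^{30}}\|r\|_{L^\infty L^{30/7}}^2\le Cy(t)^2,\\
\|N(r)\|_{L^2H^{3/8}}&\le C\|r\|_{L^6H^{3/8,4}}\|r\|_{L^6L^8}^2\le Cy(t)^3,
\end{align*}
with $C$ independent of $k$. Therefore
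$$
y(t)\le\eps_k+C\|y\|_{L^{12}(0,t)}+Cy(t)^2+Cy(t)^3,\qquad t<T_k .
$$
As long as $y$ stays below a small constant, the last two terms are absorbed, and Gronwall's lemma for $y^{12}$ gives $y\le C\eps_k$. Since $y$ is continuous and $y(0)=0$, this bound holds on $[0,T_k)$ when $k$ is large.

\smallskip
\textit{(c) Continuation.} Fix such a $k$. The coefficients of $\cF_k$ are bounded in $H^2(\Omega^R)$, so they are multipliers of $H^{3/8}$. The quadratic expressions in $r$ are bounded in $H^{3/8}$ by $C\|r\|_{H^{3/8,4}}\|r\|_{L^4}$. Hence $\cF_k(r)\in L^2(0,T_k;H^{3/8})$ by (b). Lemma \ref{duh} with $Z=L^\infty$, $\kappa=\frac34$, $a=\frac38$ and $b=2$ applies by \eqref{st2}, and gives $r\in L^2(0,T_k;L^\infty)$. By (a), the solution exists on $[0,T]$.

Finally, $u_k=v_k+r$ belongs to $\mathscr A_{R'}$ and solves the required equation, which shows that $Pu_k\in\mathscr A_{R'}$.
\end{proof}

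\noindent\textbf{Step 2.} \textit{Selection of a random wave.}

\begin{lemma}\label{gauss}
Let $\mathfrak H_k$ be separable complex Hilbert spaces, and let $A_k=(A_k^1,\dots,A_k^d):\mathfrak H_k\to C(\overline{Q_R})^d$ be linear maps with
\begin{equation}\label{Ak}
\sup_k\|A_k\|_{\mathfrak H_k\to L^\infty}<\infty,\qquad\|A_k\|_{\mathfrak H_k\to L^2}\to0 .
\end{equation}
For an orthonormal basis $(e_j)$ of $\mathfrak H_k$, set $\Sigma_k^{ab}:=\sum_jA_k^ae_j\,\overline{A_k^be_j}$. Then $\Sigma_k^{ab}$ is bounded in $L^\infty$, and there are $\xi_k\in\mathfrak H_k$ such that $Z_k:=A_k\xi_k$ has the following properties.
\begin{itemize}
\item[(i)] $(Z_k)$ is bounded in $L^{30}(Q_R)$.
\item[(ii)] $Z_k^a\overline{Z_k^b}-\Sigma_k^{ab}\rightharpoonup0$ weakly in $L^{10}(Q_R)$.
\item[(iii)] Every other monomial of degree $1$, $2$ or $3$ in $Z_k,\overline{Z_k}$ tends weakly to $0$ in $L^{10}(Q_R)$.
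\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Ak}, $\sum_j|A_ke_j|^2\le C$ pointwise. Choose $J_k$ so that the part $j>J_k$ of this sum has integral at most $1/k$. Let $\xi_k:=\sum_{j\le J_k}\gamma_je_j$, where the $\gamma_j$ are independent standard complex Gaussian variables. At each point $Z_k$ is Gaussian with bounded variance, so $\mathbb E\|Z_k\|_{L^{30}}^{30}\le C$.

The expectation of $Z_k^a\overline{Z_k^b}$ differs from $\Sigma_k^{ab}$ by $o(1)$ in $L^1$. The monomials in (iii) have zero expectation, by invariance under $\xi_k\mapsto e^{i\theta}\xi_k$. For any of these monomials $M$ and any $\psi\in C(\overline{Q_R})$, the Gaussian Poincar\'e inequality gives
$$
\operatorname{Var}\int_{Q_R}\psi M(Z_k)\le C\|A_k\|_{\mathfrak H_k\to L^2}^2\,\mathbb E\|\psi\,\nabla M(Z_k)\|_{L^2}^2\longrightarrow0 .
$$
Take a dense sequence $(\psi_l)$ in $C(\overline{Q_R})$. By Chebyshev's inequality, there are $l_k\to\infty$ and $\delta_k\to0$ such that, for large $k$, the following event has positive probability: $\|Z_k\|_{L^{30}}\le C'$, and each expression in (ii) and (iii), tested against $\psi_1,\dots,\psi_{l_k}$, is at most $\delta_k$ in modulus. We choose $\xi_k$ in this event.
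\end{proof}

We shall check \eqref{Ak} with the inequality
\begin{equation}\label{GN}
\|v\|_{L^\infty(\Omega^R)}\le C\|v\|_{L^2(\Omega^R)}^{1-n/4}\|v\|_{H^2(\Omega^R)}^{n/4}.
\end{equation}
We call $(w_k)\subset\mathscr W_R$ an \emph{oscillating sequence} if it is bounded in $L^{30}(Q_R)$, vanishes at $t=0$ and $t=T$, and satisfies
$$
w_k\rightharpoonup0,\qquad Pw_k\rightharpoonup0,\qquad w_k^2\rightharpoonup0,\qquad|w_k|^2w_k\rightharpoonup0 .
$$
Here and below, $\rightharpoonup$ is weak convergence in $L^{10}(Q_R)$, which implies weak convergence in $L^6L^2$. Expanding the cubic term, we see that for such a sequence and any $u\in L^\infty(Q_R)$,
\begin{equation}\label{expand}
Pw_k+N(u+w_k)-N(u)-2\lambda|w_k|^2u\rightharpoonup0 .
\end{equation}

\noindent\textbf{Step 3.} \textit{Waves create potentials.}

\begin{proposition}\label{potential}
Let $R\ge R_0$ and $0\le f\in C_c^\infty((0,T)\times\cR)$. There is an oscillating sequence with $|w_k|^2\rightharpoonup I^*f$, where $I^*$ acts at each fixed time.
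\end{proposition}

\begin{proof}
Write $\rho=(y,\eta)$ with $\eta=|\eta|\omega$ and $y=z+\alpha\omega$, where $\ell=(z,\omega)\in\mathcal L$. Then $d\rho=|\eta|^{n-1}d|\eta|\,d\alpha\,d\ell$. Choose
$$
0\le a\in C_c^\infty\big((-R-3,-R-2)\times(1,2)\big),\qquad\iint a(\alpha,\varrho)\varrho^{n-2}\,d\alpha\,d\varrho=2,
$$
and put $f_0(\tau,\rho):=f(\tau,\ell)\,a(\alpha,|\eta|)$. On the support of $f_0$, the point $y$ lies on the incoming part of the regular ray $\ell$, and $x(\sigma,\rho)=\gamma_\ell(\alpha+2|\eta|\sigma)$. By compactness there is $L$ such that $|x(\sigma,\rho)|\ge R+1$ for all these $\rho$ and all $\sigma\notin(0,L)$. Let $\theta\in C_c^\infty(\R)$ be real and equal to $1$ on $[0,L]$.

Let $\hbar=1/k$. For $c\in\mathfrak H:=L^2(\R\times\R^{2n})$ define
$$
A_k^1c(t):=\hbar^{-1/2}\iint\theta\Big(\frac{t-\tau}\hbar\Big)\sqrt{f_0(\tau,\rho)}\;c(\tau,\rho)\,W(t-\tau)g_\rho\,d\rho\,d\tau,\qquad A_k^2c:=PA_k^1c .
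$$
For large $k$ we have $g_\rho\in C_c^\infty(\Omega)$. So $A_k^1c\in C^\infty([0,T];\cH^J)$ for all $J$, and it vanishes near $t=0$ and $t=T$.

The function $(1-\hbar^2\Delta)g_\rho$ is a combination, with bounded coefficients, of packets with windows $g$, $\partial_jg$ and $\Delta g$. By \eqref{bessel}, the unitarity of $W$ and the Cauchy--Schwarz inequality in $\tau$,
$$
\|(1-\hbar^2\DB)A_k^1c(t)\|_{L^2}\le C\hbar^{n/2}\|c\| .
$$
With \eqref{GN}, this gives \eqref{Ak} for $A_k^1$.

The function $A_k^2c$ is given by the same integral, with $\theta$ replaced by $i\hbar^{-1}\theta'$. Where $\theta'\ne0$ the packets are centred outside $B_{R+1}$. So $\|A_k^2c(t)\|_{L^2(\Omega^R)}=O(\hbar^\infty)\|c\|$, by Proposition \ref{packet}. Its $H^2$ norm is polynomially bounded in $1/\hbar$. Thus \eqref{GN} gives \eqref{Ak} for $A_k^2$ as well.

By Lemma \ref{gauss}, $w_k:=A_k^1\xi_k$ is an oscillating sequence and $|w_k|^2-\Sigma_k^{11}\rightharpoonup0$. By Parseval's identity,
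$$
\Sigma_k^{11}(t,x)=\iint f_0(t-\hbar\sigma,\rho)\,\theta(\sigma)^2\,|W(\hbar\sigma)g_\rho(x)|^2\,d\rho\,d\sigma .
$$
By Proposition \ref{packet}, the probability density $|W(\hbar\sigma)g_\rho|^2$ concentrates at $x(\sigma,\rho)$. Moreover $\theta(\sigma)=1$ when this point is in $B_R$. For $\psi\in C_c(Q_R)$, dominated convergence therefore gives
\begin{align*}
\int_{Q_R}\psi\,\Sigma_k^{11}\longrightarrow{}&\int_0^T\!\!\iint f_0(t,\rho)\,\psi(t,x(\sigma,\rho))\,d\sigma\,d\rho\,dt\\
&=\int_0^T\!\!\int_\cR f\,I\psi\,d\ell\,dt=\int_{Q_R}\psi\,I^*f .
\end{align*}
The two equalities come from the normalization of $a$ and from \eqref{santalo}. Since $\Sigma_k^{11}$ is bounded, the result follows.
\end{proof}

A real potential that depends only on time can be removed by a change of phase. This leads to the class
$$
\mathscr V:=\big\{m(t)+2\lambda I^*f:\ m\in C^1([0,T];\R),\ 0\le f\in C_c^\infty((0,T)\times\cR)\big\}.
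$$
By Lemma \ref{rays}, $\mathscr V\subset\mathscr A_R$. The sign condition on $f$ disappears in the closure.

\begin{lemma}\label{sign}
If $m\in C^1([0,T];\R)$ and $f\in C_c^\infty((0,T)\times\cR;\R)$, then $m+I^*f$ lies in the closure of $\mathscr V$ in $L^{30}(Q_R)$.
\end{lemma}

\begin{proof}
Choose a constant $M$ with $M+f/(2\lambda)\ge0$, and $0\le\zeta_j\le1$ in $C_c^\infty((0,T)\times\cR)$ with $\zeta_j\to1$ pointwise. By \eqref{santalo},
$$
m-2\lambda M|\Sp|+2\lambda I^*\big(\zeta_j(M+f/(2\lambda))\big)\longrightarrow m+I^*f
$$
boundedly and almost everywhere.
\end{proof}

\noindent\textbf{Step 4.} \textit{Potentials create forces.}

\begin{proposition}\label{force}
Let $R\ge R_0$ and $G\in C_c^\infty((0,T)\times O)$, with $O$ as in Lemma \ref{rays}. There are an oscillating sequence $(w_k)$ and potentials $V_k\in\mathscr V$, bounded in $L^{30}(Q_R)$, such that
\begin{equation}\label{limits}
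V_k+2\lambda|w_k|^2\rightharpoonup0,\qquad V_kw_k\rightharpoonup G .
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta\not\equiv0$ be a real even Schwartz function with $\widehat\beta\in C_c^\infty(\R)$ and $\beta(0)=0$. Put
$$
\beta_k:=\beta\big(\sqrt{-\DB}/k\big),\qquad\Psi(z):=(2\pi)^{-n}\int_{\R^n}e^{iz\cdot\xi}\beta(|\xi|)^2\,d\xi .
$$
The function $\Psi$ is real, radial, smooth and compactly supported. By finite speed of propagation for the wave equation, the kernel of $\beta_k^2$ satisfies
\begin{equation}\label{kernel}
\beta_k^2(x,y)=k^n\Psi(k(x-y)),\qquad x\in\Omega,\quad\operatorname{dist}(y,\partial\Omega)\ge C/k .
\end{equation}
For every $\omega\in\Sp$,
$$
\int_\R\Psi(\alpha\omega)\,d\alpha=(2\pi)^{1-n}\int_{\R^{n-1}}\beta(|\xi'|)^2\,d\xi'=:c_\Psi>0 .
$$

Write $G$ as a finite sum of terms $G_i\in C_c^\infty((0,T)\times B_i)$, where $B_i$, $b_i$ and $\cN_i$ are as in Lemma \ref{rays}. Put $q_i:=G_i/(c_\Psi I^*b_i)$. Let $a\in C_c^\infty(0,T)$ be real and equal to $1$ on the time supports of the $G_i$. For $\xi\in\mathfrak H:=L^2(\Omega)$ define
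$$
A_k^1\xi:=a(t)\,k^{-n/2}\beta_kW(t)\xi,\qquad A_k^2\xi:=PA_k^1\xi,\qquad A_k^3\xi:=k\sum_i\cN_i\big(\overline{q_i}\,A_k^1\xi\big).
$$

We check \eqref{Ak}. By \eqref{GN}, it suffices to prove that, at each time,
\begin{equation}\label{three}
\|A_k^j\xi\|_{L^2(\Omega^R)}+k^{-2}\|A_k^j\xi\|_{H^2(\Omega^R)}\le Ck^{-n/2}\|\xi\|,\qquad j=1,2,3 .
\end{equation}
For $j=1$ this is the spectral theorem. So it is for $j=2$, where $a$ is replaced by $ia'$. For $j=3$, write $\beta(\tau)=\tau^2\tilde\beta(\tau)$ with $\tilde\beta$ a Schwartz function, so that $\beta_k=-k^{-2}\DB\tilde\beta_k$. This gives the case $\sigma=-1$ of
$$
\|\overline{q_i}\,A_k^1\xi\|_{H^\sigma(\R^n)}\le Ck^{\sigma-n/2}\|\xi\|,\qquad\sigma=\pm1,
$$
and the case $\sigma=1$ is immediate. Now \eqref{Nest} gives \eqref{three}.

Next we compute the covariances. Since $W(t)$ is unitary,
$$
\sum_jA_k^1e_j(t,x)\,\overline{A_k^1e_j(t,y)}=a(t)^2k^{-n}\beta_k^2(x,y).
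$$
By \eqref{kernel}, $\Sigma_k^{11}\to a^2\Psi(0)$ pointwise. As $\cN_i$ is a real operator, we also have, for large $k$,
$$
\Sigma_k^{13}(t,x)=k\sum_i\cN_i\big[q_i(t,\cdot)\Psi(k(x-\cdot))\big](x).
$$
For large $k$, the $i$-th term vanishes unless $x\in B_i$. For $x\in B_i$, by \eqref{Nloc}, it equals
$$
\int_{\Sp}b_i(\ell(x,\omega))\int_\R q_i\Big(t,x+\frac\alpha k\omega\Big)\Psi(\alpha\omega)\,d\alpha\,d\omega\longrightarrow c_\Psi\,q_i(t,x)\,I^*b_i(x)=G_i(t,x).
$$
Thus $\Sigma_k^{13}\to G$ pointwise. Both covariances are bounded, so they also converge in $L^{10}$.

Let $Z_k$ be given by Lemma \ref{gauss}, and set
$$
w_k:=Z_k^1,\qquad V_k^0:=Z_k^3+\overline{Z_k^3}-2\lambda\Psi(0)a(t)^2 .
$$
Then $(w_k)$ is an oscillating sequence and $(V_k^0)$ is bounded in $L^{30}$. The limits \eqref{limits} hold for $V_k^0$, because $|w_k|^2\rightharpoonup a^2\Psi(0)$, $Z_k^1\overline{Z_k^3}\rightharpoonup G$, and $Z_k^1$, $Z_k^3$, $Z_k^1Z_k^3$ tend weakly to $0$. Finally,
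$$
Z_k^3+\overline{Z_k^3}=I^*f_k,\qquad f_k:=2k\operatorname{Re}\sum_ib_i\,I(\overline{q_i}\,w_k)\in C_c^\infty((0,T)\times\cR).
$$
By Lemma \ref{sign} there is $V_k\in\mathscr V$ with $\|V_k-V_k^0\|_{L^{30}}\le1/k$. This replacement does not affect \eqref{limits}.
\end{proof}

\noindent\textbf{Step 5.} \textit{Proof of Theorem \ref{approx}.}

Let $R_j:=R_0+j$. Take $\vartheta\in C^\infty([0,T])$ with $\vartheta(0)=1$ and $\vartheta(T)=0$, and set
$$
u^{(0)}(t):=\vartheta(t)W(t)Eu_0\in\mathscr W_{R_3}.
$$
This function goes from $Eu_0$ to $0$. We apply Proposition \ref{correct} three times. Each time we obtain $u^{(j)}\in\mathscr W_{R_{3-j}}$ with the same initial value, and we fix $k$ so large that
\begin{equation}\label{close}
\|u^{(j)}(T)-u^{(j-1)}(T)\|_{H^{4/5}(\Omega_0)}\le\eps/3 .
\end{equation}

\smallskip
\textit{(a) A solution with a force.} Since $O$ has full measure, there are $G_k\in C_c^\infty((0,T)\times O)$ converging to $-Pu^{(0)}-N(u^{(0)})$ in $L^6(0,T;L^2(\Omega^{R_3}))$. Proposition \ref{correct}, with $v_k=u^{(0)}$ and $V_k=0$, gives $u^{(1)}$ and $G\in C_c^\infty((0,T)\times O)$ such that
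$$
Pu^{(1)}+N(u^{(1)})+G=0\quad\text{in }Q_{R_2}.
$$

\textit{(b) Replacing the force by a potential.} Let $w_k$ and $V_k$ be given by Proposition \ref{force} for this $G$ and $R=R_2$. Put $v_k:=u^{(1)}+w_k$. By \eqref{expand}, the error $Pv_k+V_kv_k+N(v_k)$ differs by a weakly null sequence from
$$
-G+V_kw_k+(V_k+2\lambda|w_k|^2)u^{(1)},
$$
which tends weakly to $0$ by \eqref{limits}. Since $w_k$ vanishes at $t=0$ and $t=T$, Proposition \ref{correct} with $G_k=0$ gives $u^{(2)}$ satisfying \eqref{close}, and a potential $m+2\lambda I^*f\in\mathscr V$, such that
$$
Pu^{(2)}+(m+2\lambda I^*f)u^{(2)}+N(u^{(2)})=0\quad\text{in }Q_{R_1}.
$$

\textit{(c) Replacing the potential by a wave.} The functions $u^{(2)}$, $m$ and $f$ are now fixed. Let $w_k$ be given by Proposition \ref{potential} for this $f$ and $R=R_1$. Put $v_k:=u^{(2)}+w_k$. By \eqref{expand}, the error $Pv_k+mv_k+N(v_k)$ differs by a weakly null sequence from
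$$
2\lambda(|w_k|^2-I^*f)u^{(2)}+mw_k,
$$
which tends weakly to $0$. Proposition \ref{correct}, with $V_k=m$ and $G_k=0$, gives $u^{(3)}$ satisfying \eqref{close} and
$$
Pu^{(3)}+m(t)u^{(3)}+N(u^{(3)})=0\quad\text{in }(0,T)\times\Omega_0 .
$$

Since $m$ is real, $u(t):=\exp\big(-i\int_0^tm\big)u^{(3)}(t)$ is a trajectory in $C([0,T];X^2)$. It satisfies $u(0)=u_0$, and $\|u(T)\|_{H^{4/5}}\le\eps$ by \eqref{close}.\qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{trap}]
By Remark \ref{remH} we may assume (H). Let $T>0$ be arbitrary and put $T':=\min(1,T/6)$. Let $\delta$ be given by Proposition \ref{local} for the time $T'$.

Starting from $u_0\in X^s$, Lemma \ref{reg} reaches a state in $X^2$ in time at most $T'$. Theorem \ref{approx} then reaches, in time $T'$, a state in $X^2$ whose $H^{4/5}$ norm is at most $\delta$. Proposition \ref{local} takes this state to $0$ in time $T'$. We stay at $0$ until time $T/2$.

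In the same way we construct a trajectory $v$ on $[0,T/2]$ from $\overline{u_1}$ to $0$. Since $\lambda$ is real, $t\mapsto\overline{v(T-t)}$ is a trajectory on $[T/2,T]$ from $0$ to $u_1$. The concatenation $u$ belongs to the class \eqref{class} and solves \eqref{nls} with $h:=\cB u|_{\Gamma_1}$.

Let $\tilde u$ be another solution in this class with the same data. For $0<t<T$, the difference $u-\tilde u$ lies in $H^2(\Omega_0)$ and satisfies the homogeneous condition on all of $\partial\Omega_0$. Hence
$$
\frac d{dt}\|u-\tilde u\|_{L^2}^2\le C\big(\|u\|_{L^\infty}^2+\|\tilde u\|_{L^\infty}^2\big)\|u-\tilde u\|_{L^2}^2,
$$
and $\tilde u=u$ by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{whole}]
Let $\Theta$ be a closed ball disjoint from $\overline D$, and let $B_{R_0}$ contain $\Theta\cup\overline D$. Extend the two states to functions in $H^s(\Omega_0)$ that vanish near $\Theta$. Apply Theorem \ref{main} with Dirichlet conditions, and restrict the solution to $D$.
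\end{proof}

\section{Concluding remarks and open problems}\label{sec5}

\subsection{Scope of the results}
In dimensions two and three, and for admissible $s$, Theorem \ref{main} answers Question $\mathcal B'$ of \cite{CRZ} with no restriction on the size of the states, the time, or the sign of $\lambda$. For boundary controls, it covers the Neumann problem and regularities below the energy space, and Theorem \ref{trap} covers a trapping configuration. These are directions left open in items (D), (B) and (E) of \cite[Section 5]{CRZ}. No stabilization or unique continuation property of the nonlinear equation is used.

In the focusing case, solutions without control may blow up. There is no conflict with the theorem, since the control can remove the state before a singularity forms.

\subsection{Open problems}
The following questions are not settled here.

\smallskip
\noindent\textbf{(A) Other regularities.} The question is asked in \cite{CRZ} for all $s\ge0$. We do not treat $s\le\frac12$, which for $n=3$ is the critical and supercritical range. Nor do we treat $s>2$, where further compatibility conditions appear on $\Gamma_2$, or $s=\frac32$ with Neumann conditions.

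\smallskip
\noindent\textbf{(B) Other dimensions and powers.} In Proposition \ref{correct}, an error in $L^2$ produces a correction in $H^\sigma$ with $\sigma<1$. This is not enough for the cubic equation with $n\ge4$, or for the quintic equation with $n=3$. In dimension one, the functions $I^*f$ are constant in space and Step 4 fails.

\smallskip
\noindent\textbf{(C) Cost of the control.} The waves have high frequencies, chosen by successive compactness arguments. The proof gives no explicit bound for $h$ in terms of $T$ and of the data.

\smallskip
\noindent\textbf{(D) Stronger trapping.} Hypothesis (H1) excludes obstacles with resonances converging to the real axis. We do not know whether approximate controllability in small time holds for every obstacle.

\end{document}
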